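\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\DD}{\mathcal D}
\newcommand{\Sy}{\mathcal S}
\newcommand{\wn}{\widetilde\nabla}
\allowdisplaybreaks

\begin{document}

\title{Global solutions for the dispersive generalized SQG equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inviscid generalized surface quasi-geostrophic equations in the plane, near a stationary state with constant gradient. The family is indexed by a parameter $\alpha$, which equals $0$ for the Euler equation and $1$ for SQG.

We prove that for every $\alpha\in(0,1)\cup(1,2)$ small, smooth and localized perturbations exist for all time and scatter. They decay at the linear rate, which is $t^{-1}$ for $\alpha<1$ and $t^{-5/6}$ for the singular velocities $\alpha>1$. To our knowledge, global existence was not known for any of these values of $\alpha$.
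\end{abstract}

\maketitle

\section{Introduction}

\subsection{The dispersive gSQG equations}
The generalized surface quasi-geostrophic (gSQG) equations \cite{PHS} are the active scalar equations
\begin{equation}\label{gsqg}
\partial_t\Theta+u\cdot\nabla\Theta=0,\qquad u=-\nabla^\perp|D|^{\alpha-2}\Theta,\qquad x\in\R^2,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$ and $\alpha\in[0,2)$. The profile $\Theta=\beta x_2$, with the fluid at rest, is a stationary state. It models a planetary vorticity gradient when $\alpha=0$ and a background temperature gradient when $\alpha=1$. Writing $\Theta=\beta x_2+\theta$ leads to
\begin{equation}\label{eq}
\partial_t\theta+u\cdot\nabla\theta=\beta\,\partial_1|D|^{\alpha-2}\theta,\qquad u=-\nabla^\perp|D|^{\alpha-2}\theta,\qquad\theta(0)=\theta_0.
\end{equation}
Sukhatme--Smith \cite{SS} studied this family as a model of dispersive turbulence. We ask whether its small solutions remain smooth for all time.

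\subsubsection{Local regularity and singularities}
Smooth data give unique smooth solutions of \eqref{gsqg} for a short time. See Constantin--Majda--Tabak \cite{CMT} for $\alpha=1$, and Chae--Constantin--C\'ordoba--Gancedo--Wu \cite{CCCGW} for $\alpha\in(1,2)$, where $u$ is less regular than $\Theta$ and a commutator estimate is needed. The right-hand side of \eqref{eq} is skew-adjoint and commutes with derivatives, so the same theory applies to \eqref{eq}. For $\alpha>0$ the conservation laws are too weak to continue these solutions, and singularities do occur in related settings, for instance for patches in a half-plane \cite{KRYZ}.

\subsubsection{Global solutions}
Special global solutions of \eqref{gsqg} are known, such as the smooth rotating solutions of Castro--C\'ordoba--G\'omez-Serrano \cite{CCG}. Stable ones were constructed for patches by C\'ordoba--G\'omez-Serrano--Ionescu \cite{CGI}, who showed that small perturbations of a half-plane disperse when $\alpha\in(1,2)$. Hunter--Shu--Zhang \cite{HSZ1,HSZ2} treated $\alpha\in(0,1]$, and Ai--Avadanei \cite{AA} lowered the regularity. In these works the unknown is a curve, and it solves a one-dimensional equation with cubic nonlinearity.

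\subsubsection{Perturbations of a constant gradient}
Equation \eqref{eq} is two-dimensional and quadratic. For $\alpha=0$ it is the $\beta$-plane equation, whose solutions are global for the same reason as those of the Euler equation. Pusateri--Widmayer \cite{PW}, following Elgindi--Widmayer \cite{EW2}, proved that its small solutions decay like $t^{-1}$ and scatter. For $\alpha=1$ and data of size $\e$, Elgindi--Widmayer \cite{EW1} obtained the lifespan $\e^{-4/3}$ and Jurja--Widmayer \cite{JW} obtained $\e^{-2}$. Global regularity for $\alpha=1$ with added dissipation is proved in \cite{KN,CMX}. Singular limits for a variant with $\alpha\in(1,2)$ are studied in \cite{KSY}. We are not aware of a global existence theorem for small smooth solutions of \eqref{eq} with $\alpha\in(0,1)\cup(1,2)$.

\subsection{The main theorem}
The substitution $\theta(t)\to\beta^{-1}\theta(t/\beta)$ reduces any $\beta>0$ to $\beta=1$, which we assume from now on. The linearized equation is
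\[
\partial_t\theta=i\Lambda(D)\theta,\qquad\Lambda(\xi):=\xi_1|\xi|^{\alpha-2}.
\]
Its smooth localized solutions decay like $t^{-1}$ if $\alpha<1$. If $\alpha>1$ the Hessian of $\Lambda$ degenerates on two lines, and the rate drops to $t^{-5/6}$. Neither rate is integrable. We show that the nonlinear solutions nevertheless behave like linear ones.

\begin{theorem}\label{main}
Let $\alpha\in(0,1)\cup(1,2)$, $N_0:=10^6$, $N_1:=2000$ and $\delta:=10^{-3}$. There is $\overline\e=\overline\e(\alpha)>0$ with the following property. If $\theta_0:\R^2\to\R$ satisfies
\begin{equation}\label{data}
\sum_{i\le N_0}\|\langle x\rangle^{202}\nabla^i\theta_0\|_{L^2}\le\e_0\le\overline\e,
\end{equation}
then \eqref{eq} has a unique global solution $\theta\in C([0,\infty);H^{N_0}\cap\dot H^{\alpha/2-1})$. It satisfies $\|\theta(t)\|_{H^{N_0}}\lesssim\e_0(1+t)^\delta$ and
\begin{equation}\label{decay}
\|\theta(t)\|_{W^{N_1,\infty}}+\|u(t)\|_{W^{N_1,\infty}}\lesssim
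\begin{cases}\e_0(1+t)^{-1},&\alpha\in(0,1),\\ \e_0(1+t)^{-5/6},&\alpha\in(1,2).\end{cases}
\end{equation}
In addition, there is $f_\infty\in H^{N_1}$ such that
\begin{equation}\label{scat}
\|\theta(t)-e^{it\Lambda}f_\infty\|_{H^{N_1}}\lesssim\e_0(1+t)^{-2/5}.
\end{equation}
\end{theorem}

No symmetry or moment condition is imposed on $\theta_0$. Undoing the normalization of $\beta$, we see that every real Schwartz datum, of any size, gives a global smooth solution of \eqref{eq} once $\beta$ is large enough. The numbers of derivatives and weights have not been optimized. The case $\alpha=1$ is not covered, because we use repeatedly that $\Lambda$ has nonzero degree of homogeneity.

\subsection{Main ideas of the proof}
We combine slowly growing energy bounds, which involve a scaling vector field, with a uniform bound in a $Z$-norm. This is the scheme used for patches in \cite{CGI}. The main difficulties arise for $\alpha>1$. Linear waves then fill a wedge, like the wake of a ship. Two families of waves overlap inside the wedge, and they form a caustic along its boundary. The slow rate $t^{-5/6}$ on the caustic is the same as for gravity-capillary water waves \cite{DIPP}.

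\subsubsection{Energy estimates}
The nonlinearity is a Jacobian, and it can be expressed through the two linear forms $\ell_\pm$ that vanish on the degenerate lines. The component of the group velocity normal to a caustic is a multiple of $\ell_\pm^2$, see \eqref{square}. Thus the Jacobian supplies exactly the factor needed for local smoothing across the caustic. Pairing local smoothing with a maximal function bound, in the manner of Kenig--Ponce--Vega \cite{KPV}, we get a bilinear estimate as strong as if the decay were $t^{-1}$. See \cite{FT} for another use of null structures against degenerate dispersion.

This estimate loses derivatives. For the quasilinear interactions we therefore use a modified energy, in the spirit of \cite{HITW}.

\subsubsection{Resonances}
We use the method of space-time resonances \cite{GMS}. The two families of waves travel together, and the nonlinearity does not vanish on their interaction. Lemma \ref{res} shows that this interaction is never resonant in time. The remaining resonances are cancelled by a double null form, as in \cite{PW}. This gives a splitting of the symbol of the kind considered in \cite{PS}. A partial normal form \cite{Sh} then controls one weight on the profile, with growth close to $t^{1/3}$.

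\subsubsection{Dispersion and decay}
Such growth leaves less than one uniformly bounded derivative of the Fourier transform of the profile. As in \cite{GPW,JW}, we compensate with many derivatives along the scaling field. Then $3/5$ of an angular derivative is enough for sharp decay. Our scaling field contains a time derivative, so it does not directly give radial regularity of the profile. It does give radial regularity of \emph{time averages} of the profile, and we apply the $Z$-norm to those. The difference between the profile and its average is small enough for a Strichartz estimate.

\subsection{Organization}
Section \ref{prelim} contains the linear and bilinear estimates, the analysis of resonances, and the bootstrap Proposition \ref{boot}. Section \ref{energy} improves the energy bounds. Section \ref{disp} improves the dispersive bounds and completes the proof of Theorem \ref{main}.

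\section{Preliminaries and the main bootstrap proposition}\label{prelim}

\subsection{Notation and norms}
Implicit constants may depend on $\alpha$. We set
\[
a:=\alpha-1,\qquad s:=2-\alpha=1-a,\qquad\gamma:=s/2,\qquad L:=\partial_t-i\Lambda(D).
\]
Let $\iota:=1$ if $\alpha>1$ and $\iota:=0$ if $\alpha<1$. We fix $\mu$ close to $1$, so that
\begin{equation}\label{param}
0<\gamma<1,\qquad a+\gamma>0,\qquad 0<\mu<1,\qquad a+\mu>\iota.
\end{equation}
The Littlewood--Paley projections $P_k$, $k\in\mathbb Z$, have radial symbols supported in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$. We write $k^+=\max(k,0)$, $k^-=\min(k,0)$, $\eta\times\sigma=\eta_1\sigma_2-\eta_2\sigma_1$, and
\[
\|g\|_{H^{\nu,n}}:=\big\||D|^\nu\langle D\rangle^{n-\nu}g\big\|_{L^2}\approx\big\|2^{\nu k^-+nk^+}\|P_kg\|_{L^2}\big\|_{\ell^2_k}.
\]

\subsubsection{The dispersion relation}
A calculation gives
\begin{equation}\label{hess}
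\nabla\Lambda=|\xi|^{-s-2}(a\xi_1^2+\xi_2^2,\,-s\xi_1\xi_2),\qquad\det\nabla^2\Lambda=s^2|\xi|^{-2s-4}(a\xi_1^2-\xi_2^2).
\end{equation}
Since $a\neq0$, we have $|\nabla\Lambda|\approx|\xi|^{-s}$. If $\alpha>1$ let
\[
\ell_\pm(\xi):=\xi_2\mp\sqrt a\,\xi_1,\qquad e_\pm:=(1,\pm2\sqrt a/s).
\]
Then
\begin{equation}\label{square}
e_\pm\cdot\nabla\Lambda(\xi)=|\xi|^{-s-2}\ell_\pm(\xi)^2,\qquad
2\sqrt a\;\eta\times\sigma=\ell_-(\eta)\ell_+(\sigma)-\ell_+(\eta)\ell_-(\sigma).
\end{equation}
Fix smooth real even functions $\Pi_\pm$, homogeneous of degree $0$, equal to $1$ near the line $\{\ell_\pm=0\}$ and supported in a narrow double cone around it. Let $\Pi:=\Pi_++\Pi_-$ and $\Pi_0:=1-\Pi$. We use the same letters for symbols and for their Fourier multipliers. \emph{If $\alpha<1$ we set $\Pi=0$ and $\Pi_0=1$, and omit all terms carrying the index $\pm$.}

\subsubsection{Space-time norms}
Let $T\ge1$ and let $I$ be a time interval of length at most $T$. We abbreviate $L^p_t(I;L^q_x)$ by $L^pL^q$, and similarly for other spatial norms. Define
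\[
\|h\|_{\mathcal M_\pm}:=\Big\|\sup_{t\in I,\ e_\pm\cdot x=y}|h(t,x)|\Big\|_{L^2_y},\qquad
\|g\|_{\mathcal N_\pm}:=\sup_y\|g\|_{L^2(I\times\{e_\pm\cdot x=y\})}.
\]
These norms are translation invariant in $x$, and $\|hg\|_{L^2L^2}\lesssim\|h\|_{\mathcal M_\pm}\|g\|_{\mathcal N_\pm}$. Our energy norms are
\begin{align*}
\|g\|_{X_k}&:=\|P_kg\|_{L^\infty L^2}+\sum_\pm2^{-k}\|\ell_\pm P_kg\|_{\mathcal N_\pm},\\
\|g\|_{X^{\nu,n}}&:=\|g\|_{L^\infty H^{\nu,n}}+\sup_k2^{\nu k^-+(n-3)k^+}\|g\|_{X_k}.
\end{align*}
With $N_2:=2100$, our dispersive norms are
\begin{align*}
\|h\|_{\DD_k}&:=T^{1/3}\|P_kh\|_{L^2L^\infty}+T^{1/2}\|P_kh\|_{L^\infty L^\infty}+T^{1/2}\|\Pi_0P_kh\|_{L^2L^\infty}\\
&\qquad+T^{1/2}\sum_\pm\Big(2^{-k}\|\ell_\pm\Pi_\pm P_kh\|_{L^2L^\infty}+\|\Pi_\pm P_kh\|_{L^2L^\infty+\mathcal M_\pm}\Big),\\
\|h\|_{\DD}&:=\sup_k2^{-\gamma k^-+N_2k^+}\|h\|_{\DD_k}.
\end{align*}
In particular
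\begin{equation}\label{crude}
\|h\|_{\DD_k}\lesssim T^{1/2}\|P_kh\|_{L^2L^\infty\cap L^\infty L^\infty}.
\end{equation}

\subsubsection{The $Z$-norm}
The operators $\Omega:=x_1\partial_2-x_2\partial_1$ and $\Gamma:=x\cdot\nabla+1$ generate commuting unitary groups on $L^2$. With $\langle\Omega\rangle=(1-\Omega^2)^{1/2}$ and $\langle\Gamma\rangle=(1-\Gamma^2)^{1/2}$, let
\[
\|G\|_Z:=\|\langle\Omega\rangle^{3/5}\langle\Gamma\rangle^5G\|_{L^2}.
\]

\subsection{Linear estimates}
We use the stationary phase formula with parameters \cite[\S7.7]{Ho}. We also use van der Corput's lemma \cite[Ch.~VIII]{St}: if $|\Psi''|\ge\lambda$ on an interval, then the integral of $e^{i\Psi}b$ over it is $O(\lambda^{-1/2}(\|b\|_{L^\infty}+\|b'\|_{L^1}))$.

\begin{lemma}\label{lin}
If $I\subset[T/2,2T]$ then $\|e^{it\Lambda}F\|_{\DD_k}\lesssim2^{\gamma k^-+2k^+}\|P_kF\|_Z$ for all $k\in\mathbb Z$.
\end{lemma}

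\begin{proof}
\textbf{Step 1: scaling.} Write $P_kF(x)=2^kG(2^kx)$ and normalize $\|G\|_Z=\|P_kF\|_Z=1$. Let $W(t):=e^{it\Lambda}G$ and $\tau:=2^{ak}T$, so that $e^{it\Lambda}P_kF(x)=2^kW(2^{ak}t,2^kx)$. We claim that, for $t\in[\tau/2,2\tau]$,
\begin{equation}\label{point}
\begin{split}
|\Pi_0W|+|\ell_\pm\Pi_\pm W|&\lesssim\tau^{-1},\\
|\Pi_\pm W|&\lesssim\tau^{-1}+\sum_d\tau^{-1}d^{-1/2}\,\mathbf 1\{|e_\pm\cdot x|\le C_0\tau d^{11/10}\},
\end{split}
\end{equation}
where $d$ runs over the dyadic numbers in $[\tau^{-1/3},1]$ and $C_0$ is a large constant.

The sum over $d$ is $O(\tau^{-5/6})$ pointwise. Its $\mathcal M_\pm$ norm is $\lesssim\sum_d\tau^{-1/2}d^{1/20}\lesssim\tau^{-1/2}$. Since also $|W|\lesssim1$, the claim gives $|W|\lesssim\min(1,\tau^{-5/6})$. After rescaling,
\[
\|e^{it\Lambda}F\|_{\DD_k}\lesssim2^{(1-5a/6)k}+2^{(1-a/2)k}+2^{sk}+2^{sk/2}.
\]
All four exponents lie in $[\gamma,2]$, so the lemma follows from \eqref{point}. The claim is trivial for bounded $\tau$, and we assume that $\tau$ is large.

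\textbf{Step 2: decomposition.} In polar coordinates $\widehat G=\sum_lG_l(\rho)e^{il\phi}$, where the $G_l$ are supported in $[1/2,2]$ and $\sum_l\langle l\rangle^{6/5}\|G_l\|^2_{H^5}\lesssim1$. Hence
\begin{equation}\label{ell1}
\sum_l\|G_l\|_{C^4}\lesssim1.
\end{equation}
On the support of $\widehat G$ write $\Pi_\pm=\sum_d\Pi_\pm\psi_d(\ell_\pm)$. Here $|\psi_d^{(j)}|\lesssim d^{-j}$ and $\psi_d$ is supported in $\{d/2\le|\ell|\le2d\}$, except that for the smallest $d$ it is supported in $\{|\ell|\le2d\}$.

Let $\omega$ be one of the cutoffs $\Pi_\pm\psi_d(\ell_\pm)$, or let $\omega=\Pi_0$ and $d=1$. Split $\omega W=W'+W''$, where $W'$ contains the modes $|l|\le c\tau d^{11/10}$ and $c$ is a small constant. We will show that
\begin{equation}\label{pieces}
|W''|\lesssim\tau^{-1.04},\qquad|W'|\lesssim\tau^{-1}d^{-1/2},
\end{equation}
and, when $\omega\ne\Pi_0$, that $|W'|\lesssim\tau^{-1}d$ for $|e_\pm\cdot x|>C_0\tau d^{11/10}$. The proof applies equally with $\psi_d(\ell)$ replaced by $(\ell/d)\psi_d(\ell)$. Summing over $d$ then gives \eqref{point}.

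\textbf{Step 3: high modes.} For fixed $\phi$, the second $\rho$-derivative of $t\Lambda+x\cdot\xi$ is $-ast\rho^{a-2}\cos\phi$, and $\omega$ has bounded variation in $\rho$. The high modes have norm $O((\tau d^{11/10})^{-3/5})$ in $L^2_\phi H^1_\rho$. Van der Corput's lemma in $\rho$ and the Cauchy--Schwarz inequality in $\phi$ give
\[
|W''|\lesssim(\tau d^{11/10})^{-3/5}\Big(\int\frac{d\phi}{1+\tau|\cos\phi|}\Big)^{1/2},
\]
with the integral taken over the directions that meet the support of $\omega\widehat G$. For $\omega=\Pi_0$ this is $\lesssim\tau^{-1.1}(\log\tau)^{1/2}$. Otherwise these directions have measure $O(d)$ and satisfy $|\cos\phi|\approx1$. We then get $\tau^{-1.1}d^{-0.16}\le\tau^{-1.04}$.

\textbf{Step 4: low modes.} By \eqref{ell1} it is enough to treat one mode, with $\|G_l\|_{C^4}\le1$. It contributes a multiple of
\[
\int e^{it\Psi(\xi)}\omega(\xi)G_l(|\xi|)\,d\xi,\qquad\Psi:=\Lambda+x\cdot\xi/t+l\phi/t.
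\]
We localize smoothly to boundedly many small boxes. Note that $\nabla^2\Psi=\nabla^2\Lambda+O(cd)$. For $\omega=\Pi_0$ the Hessian is therefore uniformly nondegenerate, and stationary phase gives $O(\tau^{-1})$.

For the other cutoffs we use the linear coordinates $(\xi_1,\ell)$, $\ell=\ell_\pm(\xi)$. On the line $\ell=0$ the derivative $\partial_{\xi_1}$ is radial. Thus $|\partial_{\xi_1}^2\Psi|\approx1$ in the narrow cone. By stationary phase, the integral in $\xi_1$ equals
\[
\psi_d(\ell)\big[t^{-1/2}e^{it\Psi^*(\ell)}b(\ell)+O(\tau^{-1})\big],\qquad\|b\|_{C^1}\lesssim1.
\]
Here $\Psi^*$ is the critical value, and the first term is absent if there is no critical point near the box. For the smallest $d$, integrating absolute values gives $\tau^{-1/2}d\approx\tau^{-1}d^{-1/2}$. For the other $d$, \eqref{hess} shows that $|(\Psi^*)''|=|\det\nabla^2\Psi|/|\partial_{\xi_1}^2\Psi|\approx d$. Van der Corput's lemma gives $\tau^{-1}d^{-1/2}$ again. This proves \eqref{pieces}.

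Finally let $|e_\pm\cdot x|>C_0\lambda$, where $\lambda:=\tau d^{11/10}\ge\tau^{19/30}$. By \eqref{square} we have $t\,e_\pm\cdot\nabla\Lambda=O(\tau d^2)$ on the support, so $|e_\pm\cdot\nabla(t\Psi)|\gtrsim\lambda$. Higher derivatives of $t\Psi$ are $O(\tau)$. Each integration by parts along $e_\pm$ therefore gains $\tau\lambda^{-2}+(\lambda d)^{-1}\lesssim\tau^{-4/15}$. The support has area $O(d)$, so four integrations by parts give $O(\tau^{-1}d)$.
\end{proof}

\begin{lemma}\label{str}
Let $t_0\in I$ and $Y_k(g):=\|P_kg(t_0)\|_{L^2}+\|P_kLg\|_{L^1L^2}$. Then
\[
\|P_kg\|_{L^2L^\infty}\lesssim T^{1/12}2^{(1-5a/12)k}\,Y_k(g),\qquad\|g\|_{X_k}\lesssim2^{k^+}Y_k(g).
\]
\end{lemma}

\begin{proof}
By Duhamel's formula and Minkowski's inequality we may assume that $g=e^{it\Lambda}g_0$. By \eqref{point} and scaling, the kernel of $e^{it\Lambda}P_k$ is $O(2^{(2-5a/6)k}|t|^{-5/6})$. Since $\int_{-T}^T|t|^{-5/6}dt\approx T^{1/6}$, the first bound follows from the $TT^*$ argument and Young's inequality.

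For the second bound we may assume $\alpha>1$. By \eqref{square}, $\Lambda$ is strictly increasing along almost every line parallel to $e_\pm$. We take $\Lambda$ as the new variable on each such line, and apply Plancherel's theorem on $\R_t\times\{e_\pm\cdot x=y\}$. This gives
\[
\|\ell_\pm P_kg\|^2_{\mathcal N_\pm}\lesssim\int\frac{\ell_\pm^2\,|\widehat{P_kg_0}|^2}{e_\pm\cdot\nabla\Lambda}\,d\xi\lesssim2^{(2+s)k}\|P_kg_0\|_{L^2}^2.\qedhere
\]
\end{proof}

\subsection{Multipliers and bilinear estimates}
We always write $\xi=\eta+\sigma$, and define
\[
\widehat{B[b](g_1,g_2)}(\xi):=\frac1{4\pi^2}\int b(\eta,\sigma)\widehat{g_1}(\eta)\widehat{g_2}(\sigma)\,d\eta.
\]
The symbols of our operators are smooth where $\eta,\sigma,\xi\ne0$, and they are supported in $\{|\eta|\le2|\sigma|\}$.

We say that $b$ has type $(A_1,A_2,A_3)$, and write $b\in\Sy^{A_1,A_2,A_3}$, if the function $b'=|\eta|^{-A_1}|\xi|^{-A_2}|\sigma|^{-A_3}b$ satisfies the following bounds on $\{|\eta|\le3|\sigma|\}$, for all $i,j\geq0$:
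\begin{align*}
|\nabla_\eta^i\nabla_\sigma^jb'|&\lesssim|\eta|^{-i}|\sigma|^{-j}&&\text{in the coordinates }(\eta,\sigma),\text{ where }|\eta|\le2|\xi|,\\
|\nabla_\xi^i\nabla_\sigma^jb'|&\lesssim|\xi|^{-i}|\sigma|^{-j}&&\text{in the coordinates }(\xi,\sigma),\text{ where }|\xi|\le2|\eta|.
\end{align*}
In the first region $|\xi|\approx|\sigma|$, and in the second $|\eta|\approx|\sigma|$. Types add under multiplication. The derivative $\nabla_\sigma$, with $\eta$ fixed, lowers $A_2$ by one. The derivative $\wn:=\nabla_\eta-\nabla_\sigma$ lowers $A_1$ by one. The function $\eta\times\sigma=\eta\times\xi$ has type $(1,1,0)$. We call $b\in\Sy^{A_1,A_2,A_3}$ a \emph{null symbol} if $b\in(\eta\times\sigma)\Sy^{A_1-1,A_2-1,A_3}$.

Rescaling the two coordinates separately, we see that for $b\in\Sy^{A_1,A_2,A_3}$
\begin{equation}\label{ker}
\begin{gathered}
P_kB[b](P_{k_1}g_1,P_{k_2}g_2)(x)=\iint K(y,y')\,P_{k_1}g_1(x-y)\,P_{k_2}g_2(x-y')\,dy\,dy',\\
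\|K\|_{L^1}\lesssim2^{A_1k_1+A_2k+A_3k_2}.
\end{gathered}
\end{equation}
If $b$ is supported in $\{|\eta|\le|\sigma|/8\}$, almost orthogonality in $k_2$ gives
\begin{equation}\label{para}
\|B[b](g_1,g_2)\|_{H^{\nu,n}}\lesssim\Big(\sum_k2^{A_1k}\|P_kg_1\|_{L^\infty}\Big)\big\||D|^{A_2+A_3}g_2\big\|_{H^{\nu,n}}.
\end{equation}

In the next lemma the inputs $g_1,g_2$ carry indices $(\nu_1,n_1)$, $(\nu_2,n_2)$. One input, which may be either of the two, is called $h$ and has index $(-\gamma,N_2)$. The other is called $g$, and its index is denoted by $(\nu',n')$.

\begin{lemma}\label{bil}
Let $b\in\Sy^{A_1,A_2,A_3}$ with $A_1,A_2\le2$ and $A_3\le0$. Assume that
\begin{equation}\label{low}
A_1>\nu_1,\qquad A_2+\nu>0,\qquad A_1+A_2+A_3+\nu>\nu_1+\nu_2,
\end{equation}
that $n,n_1,n_2\ge0$, and that $n_2\ge n+15$. If $|\eta|\gtrsim|\sigma|$ on the support of $b$, the last condition may be replaced by $n_1+n_2\ge n+15$. Let $Q:=B[b](g_1,g_2)$.

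(i) We have
\begin{align*}
T^{1/3}\|Q\|_{L^2H^{\nu,n}}+T^{1/2}\|Q\|_{L^\infty H^{\nu,n}}&\lesssim\|h\|_\DD\|g\|_{L^\infty H^{\nu',n'}},\\
T^{1/3}\|Q\|_{L^1H^{\nu,n}}&\lesssim\|h\|_\DD\|g\|_{L^2H^{\nu',n'}}.
\end{align*}

(ii) If $b$ is a null symbol and $A_2+\nu>\iota$, then
\[
\|Q\|_{L^1H^{\nu,n}}\lesssim\|h\|_\DD\|g\|_{X^{\nu',n'}}.
\]
If instead $A_2+\nu=\iota$, this bound holds for $P_kQ$, uniformly in $k$.
\end{lemma}

\begin{proof}
The dyadic versions of (i) follow from \eqref{ker} and H\"older's inequality. The dyadic version of (ii), say for $h=g_1$, is
\begin{equation}\label{nulldy}
\|P_kB[b](P_{k_1}h,P_{k_2}g)\|_{L^1L^2}\lesssim2^{A_1k_1+A_2k+A_3k_2+\iota(k_2-k)}\|h\|_{\DD_{k_1}}\|g\|_{X_{k_2}}.
\end{equation}
The contribution of $\Pi_0h$ obeys this bound by \eqref{ker}, since $\|\Pi_0P_{k_1}h\|_{L^1L^\infty}\le\|h\|_{\DD_{k_1}}$. This settles the case $\alpha<1$.

Let $\alpha>1$, $h_+:=\Pi_+P_{k_1}h$ and $g':=P_{k_2}g$. We apply \eqref{ker} to $b/(\eta\times\sigma)$ and use \eqref{square}. It remains to bound two products, uniformly under translations of the factors. The first satisfies
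\[
\|\ell_+h_+\cdot\ell_-g'\|_{L^2L^2}\le\|\ell_+h_+\|_{L^2L^\infty}\|\ell_-g'\|_{L^\infty L^2},
\]
and the second satisfies
\[
\|\ell_-h_+\cdot\ell_+g'\|_{L^2L^2}\lesssim\|\ell_-h_+\|_{L^2L^\infty+\mathcal M_+}\|\ell_+g'\|_{L^\infty L^2\cap\mathcal N_+}.
\]
Both right-hand sides are $\lesssim T^{-1/2}2^{k_1+k_2}\|h\|_{\DD_{k_1}}\|g\|_{X_{k_2}}$. The Cauchy--Schwarz inequality in $t$ gives \eqref{nulldy}. The contribution of $\Pi_-h$ and the case $h=g_2$ are treated in the same way.

It remains to sum
\[
2^{\nu k^-+nk^+}\,2^{A_1k_1+A_2k+A_3k_2+\iota'(k_2-k)}\prod_{i=1,2}2^{-\nu_ik_i^--(n_i-3)k_i^+},
\]
where $\iota'=0$ for (i) and $\iota'=\iota$ for (ii). Up to additive constants, the relevant ranges are $k_1\le k_2=k$ and $k\le k_1=k_2$. Fix $k_2$. The sum over the lowest frequency converges, because $A_1>\nu_1$ and $A_2+\nu>\iota'$. For $k_2\le0$ the result is $O(2^{(A_1+A_2+A_3+\nu-\nu_1-\nu_2)k_2})$. For $k_2\ge0$ it is $O(2^{(n+11-n_2)k_2})$ in the first range and $O(2^{(n+11-n_1-n_2)k_2})$ in the second. All these bounds are summable in $k_2$. If $|\eta|\gtrsim|\sigma|$, only the second range is needed. If $A_2+\nu=\iota$, the same bounds hold with the sum over $k$ replaced by a supremum.
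\end{proof}

\subsection{The nonlinearity and its resonances}
Let $\chi$ be a smooth function of $|\eta|/|\sigma|$, supported in $\{|\eta|\le2|\sigma|\}$, with $\chi(\eta,\sigma)+\chi(\sigma,\eta)=1$. After symmetrization, \eqref{eq} becomes
\begin{equation}\label{eqB}
L\theta=B[\mm](\theta,\theta),\qquad\mm:=(\eta\times\sigma)\big(|\sigma|^{-s}-|\eta|^{-s}\big)\chi.
\end{equation}
We also define
\[
\Phi:=\Lambda(\eta)+\Lambda(\sigma)-\Lambda(\xi),\qquad V:=\nabla\Lambda(\eta)-\nabla\Lambda(\sigma),\qquad U:=\nabla\Lambda(\xi)-\nabla\Lambda(\sigma).
\]
By the mean value theorem, $|\sigma|^{-s}-|\eta|^{-s}\in\Sy^{-s,1,-1}$ and $U\in\Sy^{1,-s,-1}$.

\begin{lemma}\label{res}
If $\eta,\sigma,\xi\ne0$, $V=0$ and $\Phi=0$, then $\eta=\sigma$ and $\eta_1=0$.
\end{lemma}

\begin{proof}
Suppose first that $\eta$ and $\sigma$ are parallel. The function $\nabla\Lambda$ is even, nonvanishing, and homogeneous of degree $-s$. So $V=0$ and $\xi\ne0$ force $\eta=\sigma$. Then $\Phi=(2-2^a)\Lambda(\eta)$, and hence $\eta_1=0$. From now on we assume that $\eta$ and $\sigma$ are not parallel, and derive a contradiction.

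\textbf{Step 1: normalization.} If $\partial_2\Lambda(\eta)=\partial_2\Lambda(\sigma)=0$, the two vectors are $(x,0)$ and $(0,y)$ in some order. Then $\Phi=x(|x|^{-s}-|\xi|^{-s})\ne0$. Otherwise the slopes $y_1=\eta_2/\eta_1$ and $y_2=\sigma_2/\sigma_1$ are finite, nonzero and distinct, and they have the same sign by \eqref{hess}. At slope $y$ we have $\partial_1\Lambda/\partial_2\Lambda=-(a+y^2)/(sy)$, so $V=0$ gives $y_1y_2=a$. In particular $a>0$ and $0<s<1$.

By symmetry we may assume that $0<y_1<y_2$ and $\eta_1>0$. Then $y_1<1$. Put
\[
A:=1+y_1^2<2,\qquad\Delta:=y_2-y_1,\qquad g(y):=y_1+y_2-sy.
\]
We have $g(y_1)=y_2A$ and $g(y_2)=y_1(1+y_2^2)$. Using $\partial_2\Lambda(\eta)=\partial_2\Lambda(\sigma)$, we may rescale so that
\[
|\eta|^{-s}=g(y_1),\qquad|\sigma|^{-s}=g(y_2)=g(y_1)-s\Delta.
\]
Write $\sigma_1=-\lambda\eta_1$. The equation $\Phi=0$ reads
\begin{equation}\label{reseq}
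g(y_1)-\lambda g(y_2)=(1-\lambda)|\xi|^{-s}.
\end{equation}

\textbf{Step 2: the cases $\lambda<0$ and $\lambda\ge1$.} If $\lambda<0$ then $\eta\cdot\sigma>0$. So $|\xi|^{-s}$ is smaller than both $g(y_1)$ and $g(y_2)$, which contradicts \eqref{reseq}.

Next let $H(y):=g(y)^{-a/s}(1+y^2)^{-1/2}$, so that $|\Lambda(\eta)|=H(y_1)$ and $|\Lambda(\sigma)|=H(y_2)$. On $(y_1,y_2)$ we have
\[
(\log H)'=\frac{(y-y_1)(y-y_2)}{g(y)(1+y^2)}<0.
\]
Thus $|\Lambda(\sigma)|<|\Lambda(\eta)|$, and the left-hand side of \eqref{reseq} is positive. This excludes $\lambda\ge1$.

\textbf{Step 3: the case $0<\lambda<1$.} Let $\zeta:=\lambda\Delta/A>0$, so that $\Delta/g(y_1)=\zeta/(\lambda y_2)$. Since $\lambda y_1y_2<1$,
\[
\frac{|\sigma|}{|\eta|}=\Big(1-\frac{s\Delta}{g(y_1)}\Big)^{-1/s}\ge1+\frac{\zeta}{\lambda y_2}\ge1+y_1\zeta.
\]
On the other hand,
\[
|\sigma|^2/|\eta|^2=\lambda^2(1+y_2^2)/A=\lambda^2+2\lambda y_1\zeta+A\zeta^2.
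\]
Comparing these two formulas and using $\lambda<1$, we find
\begin{equation}\label{circ}
1-\lambda^2\le\zeta^2.
\end{equation}
We also have $|\xi|\ge|\eta\times\sigma|/|\eta|=\zeta|\eta|$. By \eqref{reseq} and Bernoulli's inequality,
\[
\frac1\zeta\ge\frac{|\eta|}{|\xi|}=\Big(1+\frac{s\zeta}{(1-\lambda)y_2}\Big)^{1/s}\ge1+\frac{\zeta}{(1-\lambda)y_2}.
\]
Hence $\zeta<1$ and $\zeta^2\le y_2(1-\lambda)(1-\zeta)$. Together with \eqref{circ} this gives $1+\lambda\le y_2(1-\zeta)$. Now $y_2=y_1+A\zeta/\lambda<1+2\zeta/\lambda$, and \eqref{circ} implies $1-\zeta\le\lambda^2$. Therefore
\[
1+\lambda<(1-\zeta)+\frac{2\zeta(1-\zeta)}{\lambda}\le\lambda+2\zeta\sqrt{1-\zeta}\le\lambda+\frac4{3\sqrt3}.
\]
This is false, and the lemma follows.
\end{proof}

\begin{lemma}\label{split}
There are $\kappa\in(0,1/100)$, a vector-valued null symbol $q\in\Sy^{1,1,0}$, and a symbol $r\in\Sy^{0,1,0}$ such that
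\begin{equation}\label{mqr}
\mm=V\cdot q+i\Phi r.
\end{equation}
If $\eta\in\operatorname{supp}\Pi$ and $|\eta|\le3\kappa|\sigma|$, then $q=0$ and $|\Phi|\approx|\eta|^a$.
\end{lemma}

\begin{proof}
Let $c:=|\sigma|^{-s}-|\eta|^{-s}$. We solve $c=V\cdot q_0+i\Phi r_0$ with $q_0\in\Sy^{0,0,0}$ and $r_0\in\Sy^{-1,0,0}$, and then multiply by $(\eta\times\sigma)\chi$. It is enough to do this on each set of a finite conic cover, and to glue with a partition of unity that is homogeneous of degree $0$.

The function $\partial_2\Lambda=-(s/2)\rho^{-s}\sin2\phi$ has no critical points. Hence
\begin{equation}\label{zonal}
|\nabla^2\Lambda(\sigma)\xi|\approx|\xi||\sigma|^{-1-s}
\end{equation}
for all $\sigma\neq0$ and all $\xi$ in a narrow double cone around the vertical axis. We take this cone disjoint from $\operatorname{supp}\Pi$. Let $\omega$ be smooth and homogeneous of degree $0$, equal to $0$ near the vertical axis and to $1$ outside the cone. Then $|\Lambda(\xi)|\approx|\xi|^a$ on $\operatorname{supp}\omega$. We choose $\kappa$ small, depending on $\omega$.

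On $\{|\eta|<5\kappa|\sigma|\}$ the functions $c$ and $V$ have type $(-s,0,0)$, and $|V|\approx|\eta|^{-s}$. The phase $\Phi=\Lambda(\eta)+O(\kappa^s|\eta|^a)$ has type $(a,0,0)$. We set
\begin{equation}\label{q0r0}
q_0:=(1-\omega(\eta))\,cV/|V|^2,\qquad r_0:=\omega(\eta)\,c/(i\Phi).
\end{equation}

On $\{|\xi|<5\kappa|\sigma|\}$ the functions $c$ and $V$ have type $(0,1,-1-s)$, and
\[
V=-\nabla^2\Lambda(\sigma)\xi+O(\kappa|\xi||\sigma|^{-1-s}).
\]
The phase $\Phi=-\Lambda(\xi)+O(\kappa^s|\xi|^a)$ has type $(0,a,0)$. We use \eqref{q0r0} with $\omega(\xi)$ in place of $\omega(\eta)$. By \eqref{zonal}, $q_0$ has type $(0,0,0)$. The symbol $r_0$ has type $(0,s,-1-s)$, which on this set implies type $(-1,0,0)$.

The set $\{4\kappa|\sigma|\le|\eta|\le3|\sigma|,\ |\xi|\ge4\kappa|\sigma|\}$ is compact modulo dilations. Near a point where $\Phi\ne0$ we take $(q_0,r_0)=(0,c/(i\Phi))$. Near a point where $V\ne0$ we take $(q_0,r_0)=(cV/|V|^2,0)$. By Lemma \ref{res}, the remaining points have $\eta=\sigma$ and $\eta_1=0$. There $\nabla^2\Lambda(\eta)$ is invertible, by \eqref{hess}. Nearby we can write $V=\mathbf M(\eta-\sigma)$ and $c=c'\cdot(\eta-\sigma)$, with a symmetric invertible matrix $\mathbf M$ and a vector $c'$, both smooth and homogeneous of degree $-1-s$. We take $(q_0,r_0)=(\mathbf M^{-1}c',0)$.

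We choose the partition of unity so that only \eqref{q0r0} is used on $\{|\eta|\le3\kappa|\sigma|\}$. This gives the last assertion.
\end{proof}

\subsection{Vector fields and normal forms}
Equation \eqref{eqB} is invariant under $\theta\to\lambda^{-1}\theta(\lambda^at,\lambda x)$. Accordingly, let
\[
S:=at\partial_t+x\cdot\nabla-1,\qquad\theta^{(j)}:=S^j\theta.
\]
For sequences $g=(g^{(i)})$ and $h=(h^{(i)})$ we write
\[
B_j[b](g,h):=\sum_{i=0}^j\binom ji B[b](g^{(i)},h^{(j-i)}).
\]
Operators act on such sequences term by term. Since $LS=(S+a)L$ and $\mm$ is homogeneous of degree $\alpha$,
\begin{equation}\label{eqS}
L\theta^{(j)}=B_j[\mm](\theta,\theta).
\end{equation}

The operator $J:=e^{it\Lambda}xe^{-it\Lambda}=x+t\nabla\Lambda(D)$ commutes with $L$. On the Fourier side one checks that
\begin{align*}
LB[b](g,h)&=B[i\Phi b](g,h)+B[b](Lg,h)+B[b](g,Lh),\\
JB[b](g,h)&=B[b](g,Jh)+B[i\nabla_\sigma b](g,h)+tB[Ub](g,h),\\
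tB[V\cdot b](g,h)&=B[b](Jg,h)-B[b](g,Jh)+B[i\wn\cdot b](g,h).
\end{align*}
The last identity, in which $b$ is vector-valued, is an integration by parts in $\eta$. Define
\begin{equation}\label{vwz}
v^{(j)}:=\theta^{(j)}-B_j[r](\theta,\theta),\qquad z^{(j)}:=tB_j[Ur](\theta,\theta),\qquad w^{(j)}:=J\theta^{(j)}-z^{(j)}.
\end{equation}
The three identities and \eqref{mqr} give
\begin{equation}\label{eqv}
\begin{split}
Lv^{(j)}={}&t^{-1}\big\{B_j[q](J\theta,\theta)-B_j[q](\theta,J\theta)+B_j[i\wn\cdot q](\theta,\theta)\big\}\\
&-B_j[r](L\theta,\theta)-B_j[r](\theta,L\theta)
\end{split}
\end{equation}
and
\begin{equation}\label{eqw}
\begin{split}
Lw^{(j)}={}&B_j[\mm](\theta,J\theta)+B_j[Uq](J\theta,\theta)-B_j[Uq](\theta,J\theta)\\
&+B_j[i\nabla_\sigma\mm+i\wn\cdot(Uq)-Ur](\theta,\theta)\\
&-tB_j[Ur](L\theta,\theta)-tB_j[Ur](\theta,L\theta).
\end{split}
\end{equation}
In each term containing $q$, the vector index of $q$ is contracted with that of $J$ or $\wn$.

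We will apply Lemma \ref{bil} only in the following cases.
\begin{equation}\label{table}
\begin{array}{c|c|c}
\text{symbol}&\text{type}&(\nu_1,\nu_2,\nu)\\ \hline
\mm&(a,2,-1)&(-\gamma,-\gamma,-\gamma),\ (-\gamma,\mu,\mu)\\
Uq&(2,a,-1)&(-\gamma,\mu,\mu),\ (\mu,-\gamma,\mu)\\
q&(1,1,0)&(-\gamma,\mu,0),\ (\mu,-\gamma,0)\\
\nabla_\sigma\mm&(a,1,-1)&(-\gamma,-\gamma,\mu)\\
Ur,\ \wn\cdot(Uq)&(1,a,-1)&(-\gamma,-\gamma,\mu)\\
r,\ \wn\cdot q&(0,1,0)&(-\gamma,-\gamma,0)
\end{array}
\end{equation}
In every case \eqref{low} follows from \eqref{param}. The symbols in the first three rows are null symbols. We have $A_2+\nu>\iota$ in the first two rows and $A_2+\nu\ge\iota$ in the third.

\subsection{The main bootstrap proposition}
Define the numbers of derivatives
\[
K_j:=\begin{cases}N_0-20j,&0\le j\le100,\\20(200-j),&100<j\le200,\end{cases}
\qquad K'_j:=20(101-j),\quad0\le j\le100.
\]
Both sequences decrease by at least $20$ at each step. Also $N_2\ge K'_0+15$ and $N_2\ge K_{101}+15$. At $t=0$ we have $\theta^{(j)}=(x\cdot\nabla-1)^j\theta_0$ and $w^{(j)}=x\theta^{(j)}$. Since $L^1\cap L^2\subset\dot H^{-\gamma}$, assumption \eqref{data} gives
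\begin{equation}\label{init}
\sum_{j\le200}\|\theta^{(j)}(0)\|_{H^{-\gamma,K_j}}+\sum_{j\le100}\|w^{(j)}(0)\|_{H^{\mu,K'_j}}\lesssim\e_0.
\end{equation}

The standard energy method (see \cite{CCCGW} for $\alpha>1$) gives a unique local solution in $H^{-\gamma,N_0}$, which continues as long as this norm stays bounded. On any compact interval of existence $[0,T_*]$,
\begin{equation}\label{qual}
\theta^{(j)}\in C_tH^{-\gamma,K_j}\quad(j\le200),\qquad J\theta^{(j)}\in C_tH^{\mu,K'_j}\quad(j\le100).
\end{equation}
This is the usual persistence of regularity and weights. One truncates $\eta,\sigma,\xi$ in \eqref{eqB} smoothly to a large annulus, so that the equation becomes an ODE in weighted Sobolev spaces. The equations for $\theta^{(j)}$, $j\geq1$, and for $J\theta^{(j)}$ are linear in their top-order unknowns. The cancellation \eqref{sym} below and Gronwall's inequality then give bounds independent of the truncation.

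\begin{proposition}[Main bootstrap]\label{boot}
Let $\theta$ be a real solution on $[0,T_*]$ satisfying \eqref{init} and \eqref{qual}. For integers $m\ge0$ with $2^m-1\le T_*$, let $I_m:=[2^m-1,2^{m+1}-1]\cap[0,T_*]$. Taking $I=I_m$ and $T=2^m$ in all norms, set
\[
\mathcal E_m:=T^{-\delta}\sum_{j\le200}\|\theta^{(j)}\|_{X^{-\gamma,K_j}}+T^{-1/3-\delta}\sum_{j\le100}\|w^{(j)}\|_{X^{\mu,K'_j}},\qquad
\mathcal F_m:=\sum_{j\le100}\|\theta^{(j)}\|_\DD.
\]
Suppose that
\begin{equation}\label{ass}
\sup_m\,(\mathcal E_m+\mathcal F_m)\le\e_1,
\end{equation}
where $\e_1$ is sufficiently small depending on $\alpha$. Then, uniformly in $T_*$,
\[
\sup_m\,(\mathcal E_m+\mathcal F_m)\lesssim\e_2:=\e_0+\e_1^2.
\]
\end{proposition}

We bound $\mathcal E_m$ in Proposition \ref{propE} and $\mathcal F_m$ in Proposition \ref{propD}.

\section{Energy estimates}\label{energy}

\begin{proposition}\label{propE}
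Under the hypotheses of Proposition \ref{boot}, $\sup_m\mathcal E_m\lesssim\e_2$.
\end{proposition}

We first treat the part of the linearized equation in which derivatives could be lost. All other terms will be sources, estimated in $L^1_t$.

\subsection{The paradifferential equation}
Let $\chi_0$ be a smooth function of $|\eta|/|\sigma|$, equal to $1$ for $|\eta|\le\kappa|\sigma|$ and supported in $\{|\eta|\le2\kappa|\sigma|\}$. Note that $\chi=1$ on its support.

\begin{lemma}\label{paralem}
Let $\nu\in\{-\gamma,\mu\}$, $0\le n\le N_0$ and $H=H^{\nu,n}$. Suppose that $g\in C(I_m;H)$ solves
\begin{equation}\label{paraeq}
Lg=B[\chi_0\mm](\theta,g)+F.
\end{equation}
Then, with $t_0=2^m-1$,
\begin{align}
\|g\|_{L^\infty H}&\le(1+C\e_1)\|g(t_0)\|_H+C\|F\|_{L^1H},\label{en1}\\
\|g\|_{X^{\nu,n}}&\lesssim\|g(t_0)\|_H+\|F\|_{L^1H}.\label{en2}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Step 1: symmetrization.} Let $p(\xi):=|\xi|^\nu\langle\xi\rangle^{n-\nu}$ and $G:=p(D)g$. To justify the calculations below, one may replace $p$ by $p\langle\epsilon\xi\rangle^{-2}$ and let $\epsilon\to0$, since all symbol bounds are uniform in $\epsilon$. We have $LG=\mathcal AG+pF$, where
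\[
\mathcal A:=B[b_1](\theta,\cdot),\qquad b_1:=\chi_0\mm\,p(\xi)/p(\sigma)\in\Sy^{a,1,0}.
\]
Since $\theta$ and $b_1$ are real, $\mathcal A^*$ has symbol $b_1(-\eta,\xi)$. Let
\[
E(\eta,\sigma,\xi):=(|\sigma|^{-s}-|\eta|^{-s})\chi_0(\eta,\sigma)p(\xi)/p(\sigma).
\]
Then
\begin{equation}\label{sym}
\mathcal A+\mathcal A^*=B[b_2](\theta,\cdot),\qquad b_2=(\eta\times\sigma)\big[E(\eta,\sigma,\xi)-E(\eta,\xi,\sigma)\big]\in\Sy^{\alpha,0,0},
\end{equation}
because the difference gains a factor $|\eta|/|\sigma|$. The symbol $b_2$ is supported in $\{|\eta|\le3\kappa|\sigma|\}$. Hence
\begin{equation}\label{dG}
\frac d{dt}\|G\|_{L^2}^2=\langle B[b_2](\Pi_0\theta,G),G\rangle+\langle B[b_2](\Pi\theta,G),G\rangle+2\operatorname{Re}\langle pF,G\rangle.
\end{equation}
By \eqref{ass}, $\sum_k2^{\alpha k}\|\Pi_0P_k\theta\|_{L^1L^\infty}\lesssim\e_1$. So, by \eqref{para}, the time integral of the first term is $O(\e_1\|G\|^2_{L^\infty L^2})$. If $\alpha<1$ the second term vanishes, and both \eqref{en1} and \eqref{en2} follow. In the rest of the proof $\alpha>1$.

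\textbf{Step 2: the modified energy.} Let $\Upsilon(t):=\sum_k2^{3k^+}\|P_k\theta(t)\|_{L^\infty}$. From \eqref{ass}, \eqref{eqB} and \eqref{ker}, using $a>0$, we get
\begin{equation}\label{Ups}
\|\Upsilon\|_{L^2(I_m)}+\|\Upsilon\|_{L^\infty(I_m)}\lesssim\e_1,\qquad\sum_k2^{k^+}\|P_kL\theta\|_{L^\infty}\lesssim\Upsilon^2.
\end{equation}
By Lemma \ref{split}, $b_3:=b_2\Pi(\eta)/(i\Phi)$ belongs to $\Sy^{1,0,0}$. Let $\mathcal C_h:=B[b_3](h,\cdot)$. Then
\begin{equation}\label{dC}
\begin{split}
\frac d{dt}\langle\mathcal C_\theta G,G\rangle={}&\langle B[b_2](\Pi\theta,G),G\rangle+\langle\mathcal C_\theta pF,G\rangle+\langle\mathcal C_\theta G,pF\rangle\\
&+\big\langle\big(\mathcal C_{L\theta}+(\mathcal A+\mathcal A^*)\mathcal C_\theta+[\mathcal C_\theta,\mathcal A]\big)G,G\big\rangle.
\end{split}
\end{equation}
By \eqref{para}, the operators $\mathcal C_\theta$ and $\mathcal A+\mathcal A^*$ have norm $O(\Upsilon)$ on $L^2$, and $\mathcal C_{L\theta}$ has norm $O(\Upsilon^2)$.

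The expression $[\mathcal C_\theta,\mathcal A]G$ is trilinear in $\widehat\theta(\eta)$, $\widehat\theta(\eta')$ and $\widehat G(\sigma)$. Its symbol is
\[
\big[b_3(\eta,\sigma+\eta')-b_3(\eta,\sigma)\big]b_1(\eta',\sigma)-\big[b_1(\eta',\sigma+\eta)-b_1(\eta',\sigma)\big]b_3(\eta,\sigma),
\]
which is supported in $\{|\eta|,|\eta'|\le|\sigma|/8\}$. We write each difference as the integral of a $\sigma$-derivative. This shows that the symbol is $O(|\eta||\eta'|^{1+a}+|\eta|^2|\eta'|^a)$, and that each derivative in $\eta$, $\eta'$ or $\sigma$ gains the inverse length of that variable. The argument that gave \eqref{para} now shows that the commutator has norm $O(\Upsilon^2)$.

We subtract \eqref{dC} from \eqref{dG}, integrate in time, and use \eqref{Ups}. The result is
\[
\|g\|_{L^\infty H}^2\le\|g(t_0)\|_H^2+C\e_1\|g\|_{L^\infty H}^2+C\|g\|_{L^\infty H}\|F\|_{L^1H},
\]
which implies \eqref{en1}.

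\textbf{Step 3: local smoothing.} Let $b_4:=\chi_0\mm\,\Pi(\eta)/(i\Phi)\in\Sy^{0,1,0}$ and $g':=B[b_4](\theta,g)$. Then
\[
L(g-g')=B[\chi_0\mm](\Pi_0\theta,g)+F-B[b_4](L\theta,g)-B[b_4]\big(\theta,B[\chi_0\mm](\theta,g)+F\big).
\]
By \eqref{para}, \eqref{ass} and \eqref{Ups}, the norm of this expression in $L^1H^{\nu,n-2}$ is $\lesssim\|g\|_{L^\infty H}+\|F\|_{L^1H}$. Likewise, the norms of $g'$ in $L^2H^{\nu,n-1}$ and $L^\infty H^{\nu,n-1}$ are $\lesssim\|g\|_{L^\infty H}$. Lemma \ref{str} therefore gives the required bound for $\|g-g'\|_{X_k}$. For $g'$ we use Bernstein's inequality in the variable $e_\pm\cdot x$, which gives
\[
\|g'\|_{X_k}\lesssim\|P_kg'\|_{L^\infty L^2}+2^{k/2}\|P_kg'\|_{L^2L^2}.
\]
At most three derivatives are lost in each case, and \eqref{en2} follows from \eqref{en1}.
\end{proof}

\subsection{The source terms}
We work on $I_m$, with $T=2^m$. For $j\le100$, Lemma \ref{bil}(i) and \eqref{ass} give
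\begin{equation}\label{aux}
\|L\theta^{(j)}\|_{L^2H^{-\gamma,N_2}}\lesssim\e_1^2T^{-1/3+\delta},\qquad\|z^{(j)}\|_{L^2H^{\mu,N_2}}\lesssim\e_1^2T^{2/3+\delta}.
\end{equation}

\begin{lemma}\label{sources}
(i) For $j\le200$, the function $\theta^{(j)}$ solves \eqref{paraeq} with $\|F\|_{L^1H^{-\gamma,K_j}}\lesssim\e_1^2T^\delta$.

(ii) For $j\le100$, the function $w^{(j)}$ solves \eqref{paraeq} with $\|F\|_{L^1H^{\mu,K'_j}}\lesssim\e_1^2T^{1/3+\delta}$.
\end{lemma}

\begin{proof}
(i) By \eqref{eqS}, $F$ is a linear combination of the following terms. Each is bounded by Lemma \ref{bil}(ii) and \eqref{ass}.
\begin{itemize}
\item $B[(1-\chi_0)\mm](\theta,\theta^{(j)})$. Here $|\eta|\ge\kappa|\sigma|$, and we put the first input in $\DD$.
\item $B[\mm](\theta^{(i)},\theta^{(j-i)})$ with $1\le i\le100$. We put the first input in $\DD$ and use $K_{j-i}\ge K_j+20$.
\item $B[\mm](\theta^{(i)},\theta^{(j-i)})$ with $i>100$. Then $j-i<100$ and $N_2\ge K_j+15$, so we can put the second input in $\DD$.
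\end{itemize}

(ii) Substitute $J\theta=w+z$ in the first line of \eqref{eqw}. By Lemma \ref{bil}(i) and \eqref{aux}, the terms containing $z$ and the terms in the third line are $O(\e_1^3T^{1/3+\delta})$ in $L^1H^{\mu,K'_j}$. The second line is $O(\e_1^2T^{-1/3+\delta})$ in $L^2H^{\mu,K'_j}$, and hence $O(\e_1^2T^{1/6+\delta})$ in $L^1H^{\mu,K'_j}$.

Consider the terms containing $w$. Lemma \ref{bil}(ii), with the $\theta$-factor in $\DD$, gives the bound $O(\e_1^2T^{1/3+\delta})$ in three situations:
\begin{itemize}
\item $w$ is the first input, since $N_2\ge K'_j+15$;
\item the second input is $w^{(i)}$ with $i<j$, since $K'_i\ge K'_j+20$;
\item the second input is $w^{(j)}$ and the symbol is multiplied by $1-\chi_0$.
\end{itemize}
Two terms remain. The term $B[\chi_0\mm](\theta,w^{(j)})$ is not part of $F$. For the other, Lemma \ref{split} gives
\[
B[\chi_0Uq](\theta,w^{(j)})=B[\chi_0Uq](\Pi_0\theta,w^{(j)}).
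\]
On the support of $\chi_0$ we have $|\eta|\lesssim|\sigma|\approx|\xi|$, so $\chi_0Uq\in\Sy^{\alpha,0,0}$. By \eqref{para}, this term is bounded in $L^1H^{\mu,K'_j}$ by
\[
C\sum_k2^{\alpha k}\|\Pi_0P_k\theta\|_{L^1L^\infty}\|w^{(j)}\|_{L^\infty H^{\mu,K'_j}}\lesssim\e_1^2T^{1/3+\delta}.\qedhere
\]
\end{proof}

\subsection{The improved energy bounds}
We now prove Proposition \ref{propE}. Let $(g,\lambda)$ be either $(\theta^{(j)},\delta)$ or $(w^{(j)},1/3+\delta)$. Let $c_m$ be the corresponding Sobolev norm of $g$ at time $2^m-1$. By \eqref{init}, \eqref{en1} and Lemma \ref{sources},
\[
c_0\lesssim\e_0,\qquad c_{m+1}\le(1+C\e_1)c_m+C\e_1^22^{\lambda m}.
\]
If $1+C\e_1\le2^{\delta/2}$, this gives $c_m\lesssim\e_22^{\lambda m}$. The bound on $\mathcal E_m$ follows from \eqref{en2}. \qed

\section{Scattering and pointwise decay}\label{disp}

\begin{proposition}\label{propD}
Under the hypotheses of Proposition \ref{boot}, $\sup_m\mathcal F_m\lesssim\e_2$.
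\end{proposition}

Fix $j\le100$. For $m\le1$ the bound follows from \eqref{crude}, Bernstein's inequality and Proposition \ref{propE}. For $m\ge2$ we will write $\theta^{(j)}$ on $I_m$ as a free wave plus a small remainder.

\subsection{The variation of the profile}

\begin{lemma}\label{var}
On $I_m$, $m\ge1$, we have
\begin{gather}
\sup_k\|P_kLv^{(j)}\|_{L^1L^2}\lesssim\e_1^2T^{-2/3+\delta},\label{Lv}\\
T^{1/3}\|B_j[r](\theta,\theta)\|_{L^2L^2}+T^{1/2}\|B_j[r](\theta,\theta)\|_{L^\infty L^2}\lesssim\e_1^2T^\delta,\label{Br2}\\
\|P_kB_j[r](\theta,\theta)\|_{L^2L^\infty\cap L^\infty L^\infty}\lesssim\e_1^22^kT^{-5/6}.\label{Brinf}
\end{gather}
\end{lemma}

\begin{proof}
We use \eqref{eqv}, with $t\approx T$ and $J\theta=w+z$. Inside the braces, the terms containing $w$ contribute $O(\e_1^2T^{1/3+\delta})$, by Lemma \ref{bil}(ii) with $(\nu,n)=(0,0)$; here we use $K'_i\ge20$. The other terms inside the braces obey the same bound, by Lemma \ref{bil}(i) and \eqref{aux}. The same two results bound the second line of \eqref{eqv} by $C\e_1^3T^{-2/3+\delta}$. This proves \eqref{Lv}.

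The bound \eqref{Br2} is a case of Lemma \ref{bil}(i). For \eqref{Brinf} we use \eqref{ker} with $r\in\Sy^{0,1,0}$. We put one input in $L^\infty L^\infty$ and the other in $L^2L^\infty$ or $L^\infty L^\infty$, and use $\sum_k\|\theta^{(i)}\|_{\DD_k}\lesssim\e_1$.
\end{proof}

\subsection{Time averages and the $Z$-norm}
Let $f^{(i)}(t):=e^{-it\Lambda}\theta^{(i)}(t)$. For $m\ge2$ with $2^m-1\le T_*$, choose $\psi_m\in C_c^\infty$ supported in the interior of $I_{m-1}$, with integral $1$ and $|\partial_t^i\psi_m|\lesssim_i2^{-(i+1)m}$. Define
\[
F_m:=\int\psi_m(t)f^{(j)}(t)\,dt.
\]

\begin{lemma}\label{Zlem}
For all $k$ and all such $m$, we have $\|P_kF_m\|_Z\lesssim\e_22^{-(N_2+2)k^+}$.
\end{lemma}

\begin{proof}
Let $G_2:=F_2$, and $G_m:=F_m-F_{m-1}$ for $m\ge3$. With $T=2^m$, we claim that
\begin{align}
\|P_kG_m\|_{L^2}&\lesssim\e_2T^\delta2^{-K_jk^+},\label{G1}\\
\|P_kG_m\|_{L^2}&\lesssim\e_2T^{-2/3+\delta},\label{G2}\\
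\|\langle\Omega\rangle P_kG_m\|_{L^2}&\lesssim\e_2T^{1/3+\delta},\label{G3}\\
\|\langle\Gamma\rangle^{100}P_kG_m\|_{L^2}&\lesssim\e_2T^\delta.\label{G4}
\end{align}

Proposition \ref{propE} gives \eqref{G1}, and hence also \eqref{G2} for $m=2$. For $m\ge3$ write
\[
f^{(j)}=e^{-it\Lambda}v^{(j)}+e^{-it\Lambda}B_j[r](\theta,\theta).
\]
By \eqref{Lv}, the $P_k$ projection of the first term varies by $O(\e_1^2T^{-2/3+\delta})$ in $L^2$ over $I_{m-2}\cup I_{m-1}$. By \eqref{Br2} and $\|\psi_m\|_{L^2}\lesssim T^{-1/2}$, the averages of the second term are $O(\e_1^2T^{-5/6+\delta})$. This proves \eqref{G2}.

Since $\Omega f=\partial_2(x_1f)-\partial_1(x_2f)$ and $\mu<1$, we have
\[
\|\Omega f^{(j)}\|_{L^2}\lesssim\|J\theta^{(j)}\|_{\dot H^1}\lesssim\|w^{(j)}\|_{H^{\mu,1}}+\|z^{(j)}\|_{H^{\mu,1}}.
\]
Averaging in time, and using Proposition \ref{propE} and \eqref{aux}, we obtain \eqref{G3}.

The field $S$ commutes with $e^{-it\Lambda}$, so $\Gamma f^{(i)}=f^{(i+1)}+2f^{(i)}-at\partial_tf^{(i)}$. For any test function $\psi$, an integration by parts gives
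\[
\Gamma\int\psi f^{(i)}dt=\int\psi f^{(i+1)}dt+\int\big(2\psi+a(t\psi)'\big)f^{(i)}dt.
\]
We iterate this identity up to $100$ times, starting from $\psi_m$. The test functions that appear are bounded in $L^1$, and only profiles $f^{(i)}$ with $i\le200$ occur. Thus $\|\langle\Gamma\rangle^{100}F_m\|_{L^2}\lesssim\e_2T^\delta$ by Proposition \ref{propE}. The iterated commutators of $\Gamma$ with $P_k$ are bounded on $L^2$ uniformly in $k$, so \eqref{G4} follows.

H\"older's inequality in the joint spectral representation of $\Omega$ and $\Gamma$ gives
\[
\|G\|_Z\le\|\langle\Omega\rangle G\|_{L^2}^{0.6}\,\|\langle\Gamma\rangle^{100}G\|_{L^2}^{0.05}\,\|G\|_{L^2}^{0.34}\,\|G\|_{L^2}^{0.01}.
\]
For $G=P_kG_m$ we bound the four factors by \eqref{G3}, \eqref{G4}, \eqref{G2} and \eqref{G1}, in this order. The resulting power of $T$ is $0.2-\frac23(0.34)+\delta<-1/40$. Therefore
\[
\|P_kG_m\|_Z\lesssim\e_22^{-m/40}2^{-K_jk^+/100}.
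\]
Since $K_j/100\ge N_2+2$, the lemma follows by summing over $m$.
\end{proof}

\subsection{Proof of Proposition \ref{propD}}
On $I_m$, $m\ge2$, write $\theta^{(j)}=e^{it\Lambda}F_m+R$. Lemmas \ref{lin} and \ref{Zlem} give $\|e^{it\Lambda}F_m\|_\DD\lesssim\e_2$. We split the remainder as
\[
R=R'+B_j[r](\theta,\theta),\qquad R':=v^{(j)}-e^{it\Lambda}F_m.
\]
We have $LR'=Lv^{(j)}$. The argument for \eqref{G2}, now on $I_{m-1}\cup I_m$, gives
\[
\|P_kR'\|_{L^\infty L^2}+\|P_kLR'\|_{L^1L^2}\lesssim\e_2T^{-2/3+\delta}.
\]
We apply Lemma \ref{str} and Bernstein's inequality to $R'$, and \eqref{Brinf} to the quadratic term. The exponents $1$ and $1-5a/12$ lie in $[\gamma,2]$, so
\begin{equation}\label{R1}
\|P_kR\|_{L^2L^\infty\cap L^\infty L^\infty}\lesssim\e_22^{\gamma k^-+2k^+}T^{-7/12+\delta}.
\end{equation}
For $k\ge0$, Proposition \ref{propE} and Bernstein's inequality also give
\begin{equation}\label{R2}
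\|P_kR\|_{L^2L^\infty\cap L^\infty L^\infty}\lesssim\e_22^{(1-K_j)k}T^{1/2+\delta}.
\end{equation}
For $k<0$ we use \eqref{R1}. For $k\ge0$ we take the geometric mean of \eqref{R1} and \eqref{R2} with weights $0.99$ and $0.01$. In both cases
\[
\|P_kR\|_{L^2L^\infty\cap L^\infty L^\infty}\lesssim\e_2T^{-1/2}2^{\gamma k^--N_2k^+}.
\]
By \eqref{crude}, $\|R\|_\DD\lesssim\e_2$. This proves Proposition \ref{propD}, and with it Proposition \ref{boot}. \qed

\subsection{Proof of Theorem \ref{main}}

\subsubsection{Global existence}
Let $\mathcal Q(T_*):=\sup_m(\mathcal E_m+\mathcal F_m)$. By \eqref{init} and Bernstein's inequality, $\mathcal Q(0)\lesssim\e_0$. Suppose that $T_*$ is increased by a small amount. By \eqref{qual} and Bernstein's inequality, the $L^\infty_t$ norms in $\mathcal Q$ change little, and the $L^2_t$ norms over the added interval are small. If a new interval $I_m$ opens, the weights grow by at most a factor $\sqrt2$. So the new value of $\mathcal Q$ is at most $2\mathcal Q(T_*)+o(1)$, locally uniformly in $T_*$.

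Take $\e_1=C_1\e_0$, with $C_1$ large and then $\overline\e$ small. Proposition \ref{boot} and a continuity argument give $\mathcal Q\lesssim\e_0$ throughout the interval of existence. In particular
\begin{equation}\label{growth}
\|\theta(t)\|_{H^{-\gamma,N_0}}\lesssim\e_0(1+t)^\delta,
\end{equation}
so the solution is global.

\subsubsection{Pointwise decay}
For $t\le1$, \eqref{decay} follows from \eqref{growth}, so let $t\ge1$. Let $Q$ be a component of $\nabla^i$ or of $\nabla^{i+1}|D|^{-s}$, with $i\le N_1$. Its symbol is homogeneous, of degree in $(-\gamma,N_2)$. Put $\lambda=1/3$ if $\alpha>1$, and $\lambda=1/2$ if $\alpha<1$, in which case $\Pi_0=1$. The bound on $\mathcal F_m$ gives
\[
\|Q\theta\|_{L^2([t,et];L^\infty)}+\|Q\theta^{(1)}\|_{L^2([t,et];L^\infty)}\lesssim\e_0t^{-\lambda}.
\]
Fix $x$ and let $h(\tau):=(Q\theta)(e^\tau t,e^{\tau/a}x)$. By homogeneity, $h'(\tau)$ is a linear combination of $Q\theta$ and $Q\theta^{(1)}$, evaluated at the same point. Hence
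\[
|Q\theta(t,x)|\le\int_0^1(|h|+|h'|)\,d\tau\lesssim\e_0t^{-1/2-\lambda},
\]
which is \eqref{decay}.

\subsubsection{Scattering}
Let $f=f^{(0)}$ and $t,t'\in I_m$, $m\ge1$. By \eqref{Lv}, \eqref{Br2} and \eqref{growth},
\[
\|P_k(f(t)-f(t'))\|_{L^2}\lesssim\e_0T^\delta\min\big(T^{-1/2},\,2^{\gamma k^--N_0k^+}\big).
\]
We take the geometric mean of the two bounds with weights $0.99$ and $0.01$, and sum over $k$. This gives $\|f(t)-f(t')\|_{H^{N_1}}\lesssim\e_0T^{-2/5}$. Summing over $m$ shows that $f(t)$ has a limit $f_\infty$ in $H^{N_1}$ and that \eqref{scat} holds. \qed

\end{document}
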